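\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title{A Roberts theorem for scheduling with submodular costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Roberts' theorem describes all truthful mechanisms on an unrestricted domain. For scheduling, such descriptions are known only for two machines, or under assumptions that limit the influence of one machine on the others. This work shows that for any number $n$ of machines with submodular costs and $m\ge n$ tasks, every deterministic truthful mechanism with a finite approximation ratio is a weighted VCG mechanism, except on degenerate instances. It follows that VCG is essentially the only mechanism with the optimal ratio $n$. It also follows that no deterministic polynomial-time truthful mechanism achieves even an exponential ratio, unless $\mathrm{NP}\subseteq\mathrm{P/poly}$.
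\end{abstract}

\section{Introduction}

This work addresses a basic question of algorithmic mechanism design: which allocation algorithms can be made truthful by payments? When the players may have arbitrary preferences over three or more outcomes, Roberts~\cite{Rob79} showed that only affine variants of the VCG mechanism are truthful. In scheduling and in combinatorial auctions, however, a player cares only about its own bundle. With three or more players, a player can then change the bundles of the others while keeping its own, and truthfulness places no direct restriction on such a change. The known characterizations for these problems either have two players~\cite{DS08,CKV08,CKK20} or restrict such changes by assumption~\cite{LMN03,KV15,NS15}.

Scheduling has been the main test case. Nisan and Ronen~\cite{NR01} observed that VCG approximates the makespan on $n$ unrelated machines within a factor $n$, and conjectured that this is optimal. Christodoulou, Koutsoupias and Kov\'acs proved a lower bound of $\sqrt{n-1}$ for submodular costs~\cite{CKK20}, then $1+\sqrt{n-1}$ for additive costs~\cite{CKK21}, and finally the conjecture~\cite{CKK23}. These proofs locate one bad instance and say little about the mechanism elsewhere. A global characterization, for scheduling and its generalizations, is posed as an open problem in~\cite{CKK21}.

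We give such a characterization for submodular costs and for every larger domain of monotone costs. A \emph{weighted VCG mechanism} has constants $\lambda_1,\dots,\lambda_n>0$ and selects a partition $(S_1,\dots,S_n)$ of the tasks that minimizes $\sum_i\lambda_ic_i(S_i)$, where $c_i$ is the cost function of machine $i$. These mechanisms are truthful and have finite approximation ratio. We prove the converse.

\begin{theorem*}
For $n\ge2$ machines with monotone submodular costs and $m\ge n$ tasks, every deterministic truthful mechanism with finite approximation ratio agrees with a weighted VCG mechanism on all instances outside a finite union of hyperplanes.
\end{theorem*}

The precise statement is Theorem~\ref{thm:main}. It assumes no anonymity, continuity, decisiveness, non-bossiness or independence of irrelevant alternatives. The exceptional instances have ties or zero costs, and some exception is unavoidable. Since any finite ratio is allowed, the theorem applies equally to the makespan, the total cost, and every other norm of the loads.

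We derive two consequences in Section~\ref{sec:lb}. First, on these domains the lower bound $n$ already holds with $n$ tasks, and a mechanism that attains it is VCG outside the exceptional instances. Second, unless $\mathrm{NP}\subseteq\mathrm{P/poly}$, no deterministic polynomial-time truthful mechanism has ratio $2^{\mathrm{poly}(n,m)}$, even for explicitly given coverage costs. This includes the total cost, which VCG minimizes exactly and which a polynomial-time algorithm approximates within $O(\log m)$ (see~\cite{CE11}).

The proof is in Section~\ref{sec:char}. From~\cite{CKK20,CKK21} we take the idea of studying slices with two machines and two tasks, and of using very high costs to keep other machines away from a task. The difficulty is that a characterization must also cover instances in which the other machines are competitive. We remove these machines one at a time. A machine that wins a task wrongly can be replaced by a \emph{flat} machine, which has the same cost for all nonempty bundles and therefore takes everything or nothing. A machine that is very cheap on one task can then serve as a \emph{witness}: as long as it wants that task, no flat machine wins. In this way the truthfulness of one machine controls the bundles of the others.

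The theorem does not cover mechanisms defined only on additive costs. It is false there, since such a mechanism may allocate each task separately by a nonlinear rule. Characterizing that domain for three or more machines remains open. So do the case $2\le m<n$ and the case of truthfulness in expectation.

\subsection{Further related work}

Lavi, Mu'alem and Nisan~\cite{LMN03} initiated the search for a Roberts theorem in combinatorial auctions. Their result for more than two players assumes independence of irrelevant alternatives. Kov\'acs and Vidali~\cite{KV15} treat strongly monotone scheduling mechanisms, and Nath and Sen~\cite{NS15} treat non-bossy allocation rules. For two machines with additive costs, Dobzinski and Sundararajan~\cite{DS08} characterize the mechanisms with finite ratio, and Christodoulou, Koutsoupias and Vidali~\cite{CKV08} the decisive ones. Two machines and two tasks with submodular costs are treated in~\cite{CKK20}. In multi-unit auctions, by contrast, good approximation does not force affine maximization~\cite{DN11}.

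For additive costs, three recent papers~\cite{ACKKS26,Li26,WXZ26} prove a lower bound of $(n+1)/2$ for mechanisms that are truthful in expectation. They average over an unbounded number of added tasks to obtain a new mechanism with strong structure; in~\cite{Li26} its marginals are task independent. Our theorem describes the given mechanism itself, at a fixed number of tasks.

On the computational side, Nisan and Ronen~\cite{NR07} showed for a class of cost minimization problems that a truthful \emph{VCG-based} mechanism is either optimal or has unbounded ratio. Our second consequence removes the restriction to VCG-based mechanisms for coverage costs. Deducing hardness from a characterization is the program of~\cite{LMN03}. Papadimitriou, Schapira and Singer~\cite{PSS08} carried it out for public projects, where every player cares about the whole outcome.

\section{Preliminaries}

There are $n\ge2$ machines and a set $M$ of $m\ge n$ tasks. The \emph{type} of machine $i$ is a monotone function $c_i:2^M\to\R_{\ge0}$ with $c_i(\emptyset)=0$. An \emph{instance} is a vector $c=(c_1,\dots,c_n)$, and the \emph{partial instance} $c_{-i}$ omits machine $i$. We write $a$, $ab$ and $M-a$ for $\{a\}$, $\{a,b\}$ and $M\setminus\{a\}$.

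For $T\subseteq M$, let $\chi_T(S)=1$ if $S\cap T\ne\emptyset$, and $\chi_T(S)=0$ otherwise. A \emph{coverage function} is a nonnegative combination $\sum_Tz_T\chi_T$. It describes a machine that pays once for each setup that its tasks need. Types come from a domain $\mathcal D$, about which we assume only that it contains all coverage functions. Examples are the coverage functions themselves, the monotone submodular functions, the monotone subadditive functions, and all monotone functions.

\subsection{Mechanism design setting}

A mechanism maps each instance to a partition $(A_1,\dots,A_n)$ of $M$ and to payments. It is \emph{truthful} if reporting $c_i$ maximizes the payment of machine $i$ minus $c_i(A_i)$, whatever the others report. Its \emph{approximation ratio} is the least $\rho_0$ such that $\max_ic_i(A_i)$ is always at most $\rho_0$ times the optimal makespan.

Let $W$ be the minimum total cost of a partition of $M$. Let $W_{-i}(T)$ be the minimum total cost of distributing $T$ among the machines other than $i$. We use a finite ratio only through the inequality $\sum_ic_i(A_i)\le\rho W$, where $\rho=n\rho_0$.

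A type is \emph{positive} if every single task has positive cost. A (partial) instance is positive if all its types are. It is \emph{$\lambda$-generic} if an equation
\[
\sum_i\lambda_i\bigl(c_i(S_i)-c_i(S_i')\bigr)=0,\qquad S_i,S_i'\subseteq M,
\]
holds only when each of its terms is zero.

\begin{theorem}\label{thm:main}
For every deterministic truthful mechanism on $\mathcal D$ with finite approximation ratio there are $\lambda_1,\dots,\lambda_n>0$ such that, on every positive $\lambda$-generic instance, the allocation minimizes $\sum_i\lambda_ic_i(A_i)$ over all partitions of $M$.
\end{theorem}

\begin{remark}
Ties must be excluded. For $n=3$, run VCG except when $c_1=c_2=z\chi_M$. In that case give $M$ to machine 3 for a payment of $2z$ if $c_3(M)<2z$, and to machine 1 for a payment of $z$ otherwise. Machines 1 and 2 still receive a best bundle at their VCG prices, and machine 3 faces a posted price. This mechanism is truthful and has finite ratio.
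\end{remark}

\subsection{Menus}

Fix a mechanism as in the theorem, and fix $c_{-i}$. By truthfulness, the payment of $i$ depends only on its bundle. Machine $i$ can obtain $\emptyset$ by reporting $z\chi_M$ with $z$ large. Let $\pi(S)$ be the largest payment for an obtainable bundle contained in $S$, and define the \emph{menu}
\[
r_i(T)=\pi(M)-\pi(M\setminus T).
\]
It is monotone in $T$ and depends only on $c_{-i}$. The \emph{charge} of a bundle $S$ is $c_i(S)+r_i(M\setminus S)$. Truthfulness and monotonicity of $c_i$ imply that $i$ is paid $\pi(A_i)$ and that $A_i$ has minimum charge.

Suppose that $i$ reports $z\chi_T$. If $z<r_i(T)$, it gets a task of $T$, so $z\le\rho W\le\rho W_{-i}(T)$. If $z>r_i(T)$, it gets no task of $T$, so $W_{-i}(T)\le\rho W\le\rho z$. Hence $r_i(T)$ is within a factor $\rho$ of $W_{-i}(T)$.

\subsection{Zero and infinite costs}

We allow infinite costs, and we redefine the mechanism at zero costs as a limit from positive ones. Let $\mathcal D^*$ consist of the positive types in $\mathcal D$ and all sums $\sum_Tz_T\chi_T$ with $z_T\in[0,\infty]$, where $\infty\cdot0=0$.

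\begin{lemma}\label{lem:ext}
There are menus for all partial instances over $\mathcal D^*$, and allocations for all instances over $\mathcal D^*$ with $W<\infty$, that agree with the given ones when the types are finite and positive, and satisfy the following.
\begin{itemize}
\item[(M1)] $r_i$ is monotone and $W_{-i}(T)/\rho\le r_i(T)\le\rho W_{-i}(T)$.
\item[(M2)] Every machine gets a bundle of minimum charge.
\item[(M3)] A machine of type $z\chi_M$, $0<z<\infty$, gets $\emptyset$ or $M$.
\item[(M4)] If $r_i(T)<L$, this remains true after adding $\delta_k\chi_M$ to each non-positive type $c_k$, for suitable $\delta_k>0$. The number $\delta_1$ and all ratios $\delta_{k+1}/\delta_k$ can be taken arbitrarily small.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a nonprincipal ultrafilter on the positive integers $H$, and a representation of each type that has infinite values. Replace every infinite coefficient by $H$ and take the limits of the menus and allocations along the ultrafilter. Properties (M1) and (M2) pass to the limit.

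In the resulting system, add $H^{-k}\chi_M$ to each non-positive type $c_k$ and take limits again. This preserves (M1) and (M2), changes nothing for positive types, and gives (M4). On positive instances (M3) follows from (M1) and (M2), because $r_i(T)>0$ for $T\ne\emptyset$. It too passes to the limit.
\end{proof}

From now on we work with this system. Comparing the bundle of $k$ with $\emptyset$, and with its bundle in a partition of minimum total cost, gives
\begin{equation}\label{eq:cost}
c_k(A_k)\le r_k(M)\qquad\text{and}\qquad c_k(A_k)\le\rho W.
\end{equation}

\section{Characterization}\label{sec:char}

\subsection{Definitions}

\begin{definition}[Flat types and tokens]
A type is \emph{flat} if it equals $z\chi_M$ with $0<z<\infty$. The \emph{token} on task $o$ with cost $\eta\in(0,\infty)$ is the type $\eta\chi_o+\infty\chi_{M-o}$. A finite type that is not flat is \emph{general}.
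\end{definition}

Two arguments recur. Both use the fact that a machine's menu does not depend on its own type.
\begin{description}
\item[Flattening.] To \emph{flatten $k$ at $z$} is to replace its type by $z\chi_M$. If $z<r_k(M)$, then $k$ gets $M$ afterwards.
\item[Witnesses.] Suppose that $u$ gets exactly $\{o\}$, at cost $\eta$. If $u$ changes to any type with $c_u(o)<\eta$, then $\{o\}$ has smaller charge than $\emptyset$. So $u$ gets a nonempty bundle, and all other flat machines get nothing.
\end{description}

\begin{definition}[Sound and admissible]
Fix a task $a$. A partial instance $c_{-t}$ is \emph{sound} if
\[
r_t(a)\ge\min_{k\ne t}c_k(a).
\]
It is \emph{admissible} if it is positive, each type is finite or a token, the tokens are on distinct tasks other than $a$, and the finite values $c_k(a)$ are distinct. Its \emph{rank} is $(g,h)$, where $g$ counts its general types and $h$ counts its types that are not tokens. Ranks are ordered lexicographically.
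\end{definition}

\begin{lemma}[Main Lemma]\label{lem:main}
There are $\lambda_1,\dots,\lambda_n>0$ such that, after the costs and the menu of each machine $i$ are multiplied by $\lambda_i$, every admissible partial instance is sound, for every task $a$.
\end{lemma}

\begin{definition}[Slice]
A \emph{slice} consists of two machines $i,l$, called \emph{members}, two tasks $a,b$, and fixed positive types for the other machines, called \emph{outsiders}. Each outsider is finite or a token on a task other than $a,b$. Let $Z\in(0,\infty]$ be the least cost of $a$ among the outsiders, with $Z=\infty$ if there are none. The \emph{slice types} are
\[
[y,\beta,\sigma]=(y+\sigma-\beta)\chi_a+\sigma\chi_b+(\beta-\sigma)\chi_{ab},\qquad 0\le\sigma\le\beta\le y+\sigma .
\]
\end{definition}

Under this type $a$ costs $y$, $b$ costs $\beta$, the two together cost $y+\sigma$, and all other tasks are free. For a member $j$ whose partner has type $c$, write
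\[
\theta_j(c)=r_j(a),\qquad q_j(c)=r_j(b),\qquad R_j(c)=r_j(ab).
\]
If $j$ has type $[y,\beta,\sigma]$, the least charges of bundles that meet $\{a,b\}$ in $\emptyset$, $b$, $a$ and $ab$ are, respectively,
\begin{equation}\label{eq:four}
R_j,\qquad\beta+\theta_j,\qquad y+q_j,\qquad y+\sigma .
\end{equation}

\begin{definition}[Closed slice]\label{def:closed}
Fix $\eps>0$ such that every outsider has $c_k(b)>2\rho^2\eps$. The slice is \emph{closed} if the following hold for $c_i=[y,\beta,\sigma]$ and $c_l=[d,\beta',\tau]$ with $y,d>0$ and $0<\beta,\beta'\le\eps$, and also with $i$ and $l$ exchanged.
\begin{itemize}
\item[(C1)] If $y+\sigma<Z$ and $d$ is large enough, then $i$ gets $a$.
\item[(C2)] If $\rho\beta'<\min(\sigma,Z-y)$ and no other machine has cost $d$ for $a$, then no outsider gets $a$ or $b$.
\end{itemize}
\end{definition}

\subsection{Outline}

After two general lemmas, Section~\ref{sec:linear} shows that the menus of a closed slice are linear, with some slope $w$. A slice whose outsiders are all tokens is closed. Section~\ref{sec:weights} shows that the slopes of these slices are ratios of fixed weights $\lambda_i$, and we rescale so that they equal 1.

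Section~\ref{sec:induction} proves the Main Lemma by induction on the rank. A counterexample yields two flat machines of which the more expensive one wins. We use the induction hypothesis to show that their slice is closed. We then look at the point where the cheapest outsider takes over task $a$, and find that the slope cannot favor the expensive machine. Section~\ref{sec:sets} passes from single tasks to arbitrary sets.

\subsection{General lemmas}

Fix a task $a$. The first lemma turns a failure of soundness into a wrong win by a flat machine.

\begin{lemma}\label{lem:flatten}
Let $c_{-t}$ be admissible and let $\mu=\min_{k\ne t}c_k(a)$. Suppose that $r_t(a)<c_t(S)<\mu$ for all $S\ne\emptyset$. Then we can flatten at most two machines other than $t$, at distinct values in $(c_t(M),\mu)$, so that the one with the lowest value gets $M$. Each flattened machine originally had $c_k(a)\le\rho\,c_t(M)$.
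\end{lemma}
\begin{proof}
Choose $z>r_t(a)$ and $\delta>0$ with $z+\delta<c_t(S)$ for all $S\ne\emptyset$. First give $t$ the type $z\chi_a+\delta\chi_M$. It does not get $a$, since $M-a$ has charge less than $z+\delta$. The machine $k$ that gets $a$ satisfies $\mu\le c_k(a)\le r_k(M)\le\rho(z+\delta)$. Flatten $k$ at some $z'\in(c_t(M),\mu)$. Now $t$ gets nothing, so $r_t(M)\le z+\delta$.

Therefore $t$ also gets nothing with the type $c_t$. The machine $l$ that then gets $a$ satisfies $z'\le c_l(a)\le r_l(M)\le\rho\,c_t(M)$. Flatten $l$ at a value in $(c_t(M),z')$.
\end{proof}

Say that $t$ \emph{leads with slack $s$ and helper $u\ne t$} if some bundle $S\ni a$ satisfies
\[
c_t(S)+\rho\,c_u(M\setminus S)\le c_t(a)+s<c_j(a)\qquad\text{for all }j\ne t .
\]

\begin{lemma}\label{lem:lead}
Suppose that $t$ leads with slack $s$ and helper $u$.
\begin{itemize}
\item[(i)] If $c_{-t}$ is sound, then $t$ gets $a$, in a bundle of cost at most $c_t(a)+s$.
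\item[(ii)] Let $k\notin\{t,u\}$ and $c_k(b)>s$. Suppose that $c_{-k}$ is sound, and that $c_{-t}$ is sound whenever $k$ is flattened slightly above $c_t(a)+s$. Then $k$ gets neither $a$ nor $b$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $y=c_t(a)$. For (i), the charge of $S$ is at most $y+s$, while every bundle without $a$ has charge at least $r_t(a)>y+s$.

For (ii), suppose that $r_k(M)>y+s$ and flatten $k$ slightly above $y+s$. Then $k$ gets $M$ while $t$ still leads, contrary to (i). So $r_k(M)\le y+s<c_k(a)$, and $k$ does not get $a$. A bundle with $b$ and without $a$ has charge at least $c_k(b)+r_k(a)>s+y\ge r_k(M)$.
\end{proof}

\subsection{Closed slices are linear}\label{sec:linear}

The next lemma plays the role of the $2\times2$ characterization in~\cite{CKK20,CKK21}. We need a separate proof because outsiders may win tasks in parts of the slice.

\begin{lemma}\label{lem:linear}
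In a closed slice the following hold for types $c=[d,\beta,\tau]$ of $l$ with $0<d<Z$ and $0<\tau\le\beta\le\eps$.
\begin{itemize}
\item[(i)] If $c,c'$ are two such types and $d<d'$, then $\theta_i(c)\le\theta_i(c')$.
\item[(ii)] If $d+\tau<Z$ and $\rho\tau<\eps$, then $0\le R_i(c)-\theta_i(c)\le\rho\tau$.
\item[(iii)] There are constants $w\in[1/\rho,\rho]$ and $\eps_0\in(0,\eps)$ such that, whenever $\beta<\min(\eps_0,d)$ and $wd+\rho\beta<Z$,
\[
\theta_i(c)=wd,\qquad q_i(c)=w\beta,\qquad R_i(c)=w(d+\tau).
\]
\end{itemize}
The same statements hold with $i,l$ exchanged and $w$ replaced by $1/w$.
\end{lemma}
\begin{proof}
Put $P_i=R_i-q_i$. Let $c_i=[y,\beta,\sigma]$ and $c_l=[d,\beta',\tau]$ be as in (C2). Then $q_i\le\rho\beta'<\sigma$ and $q_l\ge\beta/\rho>\tau$. By~\eqref{eq:four}, $i$ does not get both $a$ and $b$, and $l$ does not get $a$ without $b$. So either $i$ gets $a$ and $l$ gets $b$, or $l$ gets both. With $x=d+\tau-\beta'$, this gives
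\begin{equation}\label{eq:alt}
\bigl(y\le P_i(c_l)\text{ and }x\ge\theta_l(c_i)\bigr)\quad\text{or}\quad\bigl(y\ge P_i(c_l)\text{ and }x\le\theta_l(c_i)\bigr).
\end{equation}
Below, test values are always chosen to avoid the finitely many ties excluded in (C2).

(i) Suppose that $\theta_i(c')<y<\theta_i(c)$. Give $i$ the type $[y,\eta,\eta]$ with $\eta$ tiny. Then~\eqref{eq:alt}, with the members exchanged, gives $d'\le P_l\le d$, a contradiction.

(ii) Give $i$ the type $[D,\eta,\eta]$ with $\rho\tau<\eta\le\eps$ and $D$ large. By (C1), $l$ gets $a$. It also gets $b$, since $\tau<\eta/\rho\le q_l$. So $i$ gets neither, and $R_i\le\eta+\theta_i$. Let $\eta$ decrease to $\rho\tau$.

(iii) We first show that $q_i$ is monotone in $\beta$ across all types with $d\ge\beta$. Suppose that $\beta<\beta'$ but $q_i(c')<z<q_i(c)$, and give $i$ the type $z\chi_b$. Since $W\le z\le\rho\eps$, no outsider gets $b$, by~\eqref{eq:cost}. Against $c'$, machine $i$ refuses $b$, so $l$ gets it and $\beta'\le R_l$. Against $c$, machine $i$ gets $b$. Since $\theta_l=0$ and $d+q_l>\beta$, machine $l$ gets neither task, and $R_l\le\beta$. This is a contradiction.

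Thus $f(d)=\theta_i([d,\eps,\eps])$ and $\gamma(\beta)=q_i([\eps,\beta,\beta])$ are nondecreasing. Moreover $\theta_i(c)=f(d)$ if $f$ is continuous at $d$, and $q_i(c)=\gamma(\beta)$ if $\gamma$ is continuous at $\beta<\eps$ and $d\ge\beta$.

Next let $\rho\beta<\eps$ and $d>\beta$, and put $x=d+\tau-\beta$. We claim that
\begin{equation}\label{eq:P}
P_i(c)=f(x)\qquad\text{if $f$ is continuous at $x$ and $f(x)+\rho\beta<Z$.}
\end{equation}
Compare $c$ with $c'=[x',\eta,\eta]$. By (i), (ii) and $q_i(c')\le\rho\eta$, the value $P_i(c')$ is arbitrarily close to $f(x)$ when $x'$ is close to $x$ and $\eta$ is small. If $P_i(c)>f(x)$, take such an $x'>x$ and choose $y$ with $P_i(c')<y<\min(P_i(c),Z-\rho\beta)$. Applying~\eqref{eq:alt} to $c_i=[y,\eps,\eps]$ against $c$ and $c'$ gives $x\ge\theta_l(c_i)\ge x'$, a contradiction. If $P_i(c)<f(x)$, the same argument with $x'<x$ applies. This proves~\eqref{eq:P}.

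Now use $P_i+q_i=\theta_i+(R_i-\theta_i)$, and let $\tau\to0$ through values for which $f$ is continuous at $x$. By (ii),
\begin{equation}\label{eq:step}
f(d)=f(d-\beta)+\gamma(\beta)
\end{equation}
whenever $\rho\beta<\eps$, $\beta<d<Z$, $f(d-\beta)+\rho\beta<Z$, and the three arguments are points of continuity.

Take continuity points $\beta\to0$ along which $\gamma(\beta)/\beta$ converges, to some $w\in[1/\rho,\rho]$. For each of them choose $d_0\in(0,\beta)$ so that no point $d_0+j\beta$ is a discontinuity of $f$. Iterating~\eqref{eq:step} gives $f(d_0+j\beta)=f(d_0)+j\gamma(\beta)$, as long as the arguments stay below $Z$ and the values below $Z-\rho\beta$. Since $f(d_0)\le\rho\beta$ and $f$ is monotone, we get $f(d)=wd$ for $d<\min(Z,Z/w)$. Then~\eqref{eq:step} and monotonicity give $\gamma(\beta)=w\beta$ for all small $\beta$. Finally,~\eqref{eq:P} gives the formula for $R_i$.

By symmetry, the menu of $l$ is linear with some slope $w'$. For small additive types,~\eqref{eq:alt} says that $wd-y$ and $d-w'y$ never have opposite signs. Hence $ww'=1$.
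\end{proof}

\begin{corollary}\label{cor:flat}
In a closed slice, let $c_i=y\chi_M$ and $c_l=z\chi_M$ with $z<Z$ and $y<\min(wz,Z)$. Then $l$ gets nothing.
\end{corollary}
\begin{proof}
Choose $d<z$ with $y<wd<Z$, and give $l$ the type $[d,\tau,\tau]$ with $\tau$ small. Then $r_i(M)\ge wd>y$, so $i$ gets $M$ and $l$ gets nothing. Hence $r_l(M)\le d+\tau<z$.
\end{proof}

\subsection{The weights}\label{sec:weights}

\begin{lemma}\label{lem:weights}
There are $\lambda_1,\dots,\lambda_n>0$, with ratios at most $\rho$, such that $r_i(M)=\lambda_kz/\lambda_i$ whenever $k\ne i$ has type $z\chi_M$ and the remaining $n-2$ machines are tokens on distinct tasks.
\end{lemma}
\begin{proof}
Since $m\ge n$, two tasks $a,b$ carry no token. By~\eqref{eq:cost}, the slice with members $i,k$ is closed, with $Z=\infty$. When both members are flat, one of them gets $M$. Corollary~\ref{cor:flat}, applied in both directions, therefore gives $r_i(M)=w_{ik}z$ for all $z$, where $w_{ik}\in[1/\rho,\rho]$ and $w_{ik}w_{ki}=1$. This settles $n=2$. For $n\ge3$ we show that the slopes do not depend on the tokens, and that they multiply to 1 around every triangle.

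Let $u$ be a token on $o$ with cost $\eta$, and let $O$ be the set of tasks of the other $n-3$ tokens. We use the following observation:
\begin{equation}\label{eq:token}
c_i(M)<w_{ik}z\ \text{ and }\ c_i(M-o)+\rho\eta<c_i(M\setminus O)\quad\Longrightarrow\quad u\text{ gets }\{o\}.
\end{equation}
Indeed, $i$ gets a nonempty bundle, so $k$ gets nothing. If $u$ did not get $o$, then $i$ would get all of $M\setminus O$, which costs more than the charge of $M-o$.

\emph{Moving a token.} Let $o'$ carry no token, and choose $a\notin O\cup\{o,o'\}$. Put $\sigma=2\rho\eta$, fix $0<\eta'<\eta/(2\rho^2)$, and let $y=w_{ik}z-2\sigma$ with $z$ large. If $c_i=y\chi_M+\sigma\chi_o$, then $u$ gets $\{o\}$ by~\eqref{eq:token}. Change the type of $u$ to
\[
(\eta/2)\chi_o+\eta'\chi_{o'}+\infty\chi_{M-o-o'} .
\]
As $u$ is a witness, $k$ gets nothing. So $i$ gets $a$, and $r_i(M)\ge y$.

Now give $i$ the type $y'\chi_M+\sigma\chi_{o'}$, where $y'=y-2\sigma$. Its bundle is nonempty and has charge at most $y'+\rho\eta'$. This bundle does not contain $o'$. It contains $o$, because $r_i(o)\ge\eta/(2\rho)>\rho\eta'$. So $u$ gets exactly $\{o'\}$. Change $u$ to the token on $o'$ with cost $\eta'/2$. Again $u$ is a witness, so $i$ gets $a$ and $r_i(M)\ge y'$.

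The slope for the new tokens thus satisfies $w'_{ik}z\ge w_{ik}z-4\sigma$ for all large $z$, so $w'_{ik}\ge w_{ik}$. Exchanging $i$ and $k$ gives equality. Since every sufficiently small $\eta'$ is allowed, the slope depends neither on the cost of a token nor on a move to an unoccupied task. Such moves connect all placements of the tokens.

\emph{Triangles.} Suppose that $w_{ik}w_{kl}w_{li}>1$. Make the other $n-3$ machines tokens on distinct tasks, and let $a,b,e$ carry no token. With $K=3\rho$ and $B=M-b-e$, set
\[
c_l=y_l\chi_B+\chi_b+K\chi_e,\qquad c_i=y_i\chi_B+K\chi_b+K\chi_e,\qquad c_k=y_k\chi_B+K^2\chi_b+\chi_e .
\]
We can choose large $y_i,y_k,y_l$ with $c_i(M)<w_{ik}y_k$, $c_k(M)<w_{kl}y_l$ and $c_l(M)<w_{li}y_i$.

Suppose that $k$ gets $a$. Flattened slightly below $y_k$, it gets $M$. But if $l$ were a token on $b$ with cost 2, it would get $\{b\}$ by~\eqref{eq:token}. Since $c_l(b)=1$, machine $l$ is a witness, a contradiction. If $i$ gets $a$, argue in the same way with $k$ as a token on $e$ with cost 2. If $l$ gets $a$, use $i$ as a token on $b$ with cost $2K$.

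So the product is at most 1, and the reverse triangle shows that it equals 1. Take $\lambda_1=1$ and $\lambda_k=w_{1k}$.
\end{proof}

We now multiply the costs and the menu of each machine $i$ by $\lambda_i$. Properties (M1)--(M4) persist with a larger $\rho$, and all coverage types remain available. In Sections~\ref{sec:induction} and~\ref{sec:sets}, all weights are therefore 1.

\subsection{Proof of the Main Lemma}\label{sec:induction}

Fix $a$, and suppose that $c_{-i}$ is admissible, not sound, and of least rank $(g,h)$. Apply Lemma~\ref{lem:flatten} with a flat type for $i$. We obtain an instance in which
\begin{equation}\label{eq:bad}
c_i=y_0\chi_M,\qquad c_l=z_0\chi_M,\qquad y_0<z_0<Z=\min_{k\ne i,l}c_k(a),\qquad l\text{ gets }M.
\end{equation}
The new $c_{-i}$ is admissible and not sound, because $r_i(M)\le y_0$. Flattening does not raise the rank, so the rank is still $(g,h)$.

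If all machines other than $i,l$ are tokens, this contradicts Lemma~\ref{lem:weights}. So $Z<\infty$ and there are at most $n-3$ tokens. Choose two tasks $b,e\ne a$ that carry no token, and consider the slice with members $i,l$ and tasks $a,b$. Exactly $g$ outsiders are general.

The induction hypothesis does not directly cover the instances of this slice, because slice types are general. The next lemma overcomes this by using a member as a witness on the spare task $e$.

A \emph{variant} is a partial instance $c_{-t}$, for a machine $t$ that is not a token, with the following properties. Members have slice types or flat types. Outsiders have their original types, except that some finite ones may be flattened. The finite costs of $a$ are positive and distinct. Every variant has exactly $h$ types that are not tokens.

\begin{lemma}\label{lem:variant}
Let $c_{-t}$ be a variant and $\mu=\min_{k\ne t}c_k(a)$. It is sound in each of these cases:
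\begin{itemize}
\item[(a)] it has fewer than $g$ general outsiders;
\item[(b)] it has exactly one member with a slice type, and the cost of $a$ for this member exceeds $\rho\mu$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose not. Fix $c_t=y\chi_M+\sigma\chi_e$ with $r_t(a)<y<y+\sigma<\mu$. By (M4), we can add $\delta_j\chi_M$ to each slice type $c_j$ and keep $r_t(a)<y$. Take the $\delta_j$ and their successive ratios small enough for the estimates below. The partial instance is now admissible. By Lemma~\ref{lem:flatten}, after further flattening some flat machine gets $M$. In case (b), the member with the slice type is not flattened.

If no perturbed slice type remains, we are in case (a) and $c_{-t}$ has smaller rank. It is then sound, so $t$ gets $a$, a contradiction.

Otherwise, let $u$ be the member of largest index that still has a perturbed slice type. Thus $c_u(e)=\delta_u$. Replace $u$ by the token on $e$ with cost $2\delta_u$. In both cases, $c_{-t}$ now has at most $g$ general types and $h-1$ types that are not tokens. The same is true after flattening a general machine. It is also true of $c_{-k}$ for every general $k\ne t$, since $t$ takes the place of $k$ in the count. By minimality, all partial instances needed in Lemma~\ref{lem:lead} are sound.

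Machine $t$ leads with slack $2\rho\delta_u<\sigma$, bundle $M-e$ and helper $u$. So it gets $a$ and not $e$. Every other general machine has $c_k(e)>2\rho\delta_u$, so it does not get $e$ either. Flat machines get nothing, and the other tokens are not on $e$. Hence $u$ gets $\{e\}$. With its perturbed slice type, $u$ is therefore a witness, and no flat machine gets $M$. This is a contradiction.
\end{proof}

Let $\eps$ be as in Definition~\ref{def:closed}. Consider an instance in which both members have slice types, some outsiders may be flattened, and the finite costs of $a$ are positive and distinct. Lemmas~\ref{lem:lead}(ii) and~\ref{lem:variant}(a) give:
\begin{itemize}
\item[($*$)] If $t$ leads with slack at most $2\eps$ and the helper is a member, then no general outsider other than $t$ gets $a$ or $b$.
\end{itemize}
Below, $D$ denotes a number larger than $\rho$ times every other finite cost in the instance. By~\eqref{eq:cost}, a member with cost $D$ for $a$ does not get $a$.

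\begin{lemma}\label{lem:closed}
The slice is closed.
\end{lemma}
\begin{proof}
The argument is symmetric in the members. Let $c_i=[y,\beta,\sigma]$ and $c_l=[d,\beta',\tau]$. In (C1), $i$ leads with slack $\sigma$, and $c_{-i}$ is sound by Lemma~\ref{lem:variant}(b). So $i$ gets $a$.

For (C2), choose $\eta>\beta'$ with $\rho\eta<\min(\sigma,Z-y)$, and first give $l$ the type $[D,\eta,\eta]$. Then $i$ leads with slack $\rho\eta$ and bundle $M-b$. By Lemmas~\ref{lem:variant}(b) and~\ref{lem:lead}(i), it gets $a$ and not $b$. By ($*$) and (M3), no outsider gets $b$. So $l$ gets $b$, and $R_l\ge\eta+\theta_l>\beta'+\theta_l$. Therefore $l$ gets a nonempty bundle with its type $c_l$, and flat outsiders get nothing.

The last paragraph also applies after one finite outsider $k$ is flattened at any $z\in(y+\rho\beta',Z)$, with $z$ in place of $Z$. Hence
\[
r_k(M)\le y+\rho\beta'<Z,
\]
and no outsider gets $a$.

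It remains to show that a general outsider $k$ does not get $b$. If $d+\tau<y$, then $l$ leads with slack $\tau$, and ($*$) applies. Otherwise, Lemma~\ref{lem:variant}(a) gives $r_k(a)\ge\min(y,d)\ge y-\tau$. A bundle with $b$ and without $a$ then has charge greater than $2\eps+y-\tau>r_k(M)$.
\end{proof}

\begin{lemma}\label{lem:slope}
The slope $w$ of Lemma~\ref{lem:linear} is at least 1.
\end{lemma}
\begin{proof}
Suppose that $w<1$.

\emph{Step 1: machine $l$ is offered more than $Z$ for $a$.} Fix $y\in(wZ,Z)$ and $\tau\in(0,\eps_0)$ with $wZ+\rho\tau<y$. Let $c_i=[y,\beta,\sigma]$, where $0<\beta<w\tau$, $0<\sigma<\beta/\rho^2$ and $y+\sigma<Z$. Let $c_l=[d,\tau,\tau]$ with $y+\sigma<d<Z$.

By Lemma~\ref{lem:linear}(iii), $\beta+\theta_i<R_i<y$. So $i$ gets $b$ and not $a$, and flat outsiders get nothing. Since $i$ leads with slack $\sigma$, no general outsider gets $a$, by ($*$). Hence $l$ gets $a$ without $b$, and
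\[
R_l(c_i)\ge d+q_l(c_i)\ge d+\beta/\rho .
\]
Let $d\to Z$. By Lemma~\ref{lem:linear}(ii), the number $\Theta=\theta_l(c_i)$ is at least $Z+\beta/\rho-\rho\sigma>Z$.

\emph{Step 2: two types of $l$ with different effects on $i$.} Fix $y'\in(y,Z)$. Fix $d\in(Z,\Theta)$ different from the outsiders' costs of $a$, and $\beta'\in(0,\eps]$ with $d+\beta'<\Theta$. Put
\[
c^+=[d,\beta',\beta'],\qquad c^0=[d,\beta',0].
\]
Give $i$ the type $[y',\eta,\eta]$ with $\eta$ tiny. By Lemma~\ref{lem:linear}(i), $\theta_l\ge\Theta$, so $l$ gets $a$ with either type. With $c^0$ it also gets $b$, because $q_l>0$. With $c^+$ it does not, because $q_l\le\rho\eta<\beta'$. In the latter case $b$ goes to $i$, by ($*$) and (M3). Since $\eta$ can be arbitrarily small,
\begin{equation}\label{eq:two}
R_i(c^+)>\theta_i(c^+),\qquad R_i(c^0)=\theta_i(c^0).
\end{equation}

\emph{Step 3: the cheapest outsider.} Let $t$ be the outsider with $c_t(a)=Z$. Give $i$ the type $[D,\eta,\eta]$ with $\eta$ tiny, and give $l$ either of the two types. Then $t$ leads with slack $\rho\eta$, bundle $\{a\}$ and helper $i$. By ($*$), no other general outsider gets $a$ or $b$. Neither does $l$, by Lemma~\ref{lem:lead}(ii); the two soundness conditions hold by Lemma~\ref{lem:variant}(b).

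Suppose that $l$ has type $c^+$. By~\eqref{eq:two}, $i$ gets $b$, so flat machines get nothing. Hence $t$ is general and gets $a$ without $b$. Its charge is at least $Z+r_t(b)>Z$. The charge of $\{a,b\}$ is $c_t(ab)$, since all other tasks are free for $i$. Therefore $c_t(ab)>Z$.

Now let $l$ have type $c^0$, and take $\rho\eta<c_t(ab)-Z$. Since $t$ is general, $c_{-t}$ is sound by Lemma~\ref{lem:variant}(a). By Lemma~\ref{lem:lead}(i), $t$ gets $a$ and not $b$. Only $i$ is left to take $b$. Thus $R_i(c^0)\ge\eta+\theta_i(c^0)$, contrary to~\eqref{eq:two}.
\end{proof}

By Lemma~\ref{lem:slope}, $y_0<\min(wz_0,Z)$. Corollary~\ref{cor:flat} then says that $l$ gets nothing in~\eqref{eq:bad}. This contradiction proves the Main Lemma. \qed

\subsection{From single tasks to all sets of tasks}\label{sec:sets}

In this subsection all types are finite, and generic means $\lambda$-generic with unit weights. Each new type below has parameters that range over an open set. We choose them outside finitely many hyperplanes, so that the instance stays generic.

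A task is \emph{costly} for $c_{-k}$ if it has positive cost on every machine other than $k$. A type in $\mathcal D^*$ under which a task costs zero is a coverage function, so that task adds nothing to any bundle. Hence $W_{-k}(X)$ depends only on the costly tasks of $X$.

\begin{lemma}\label{lem:all}
If $c_{-k}$ is generic, then $r_k(X)=W_{-k}(X)$ for all $X\subseteq M$.
\end{lemma}
\begin{proof}
In a generic partial instance, the costs of a costly task are distinct. By the Main Lemma and (M4), every generic partial instance is therefore sound, for every task. We use induction on the number $s$ of costly tasks in $X$, for all machines and partial instances at once. The case $s=0$ is (M1).

\emph{Lower bound.} By monotonicity, it suffices to treat a set $T$ of $s$ costly tasks. The case $s=1$ is soundness. Let $s\ge2$ and fix $a\in T$. If the bound fails, there are a machine $i$, a generic $c_{-i}$ for which all of $T$ is costly, and a number $L$ with
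\[
r_i(T)<L<W_{-i}(T).
\]
Choose them to minimize the number of machines $k\ne i$ with $c_k(a)<L$.

Let $j\ne i$ be the machine with the least cost $\alpha=c_j(a)$. By soundness, $\alpha\le r_i(a)<L$. Give $i$ the type $y\chi_{T-a}+H\chi_a$, where $H>L$ and the number $V=y+\alpha$ lies in $(r_i(T),L)$. We claim:
\begin{itemize}
\item[($\dagger$)] An allocation of $T$ costs more than $V$ if it uses a machine other than $i,j$, or if it does not give $a$ to $j$.
\end{itemize}
Indeed, it costs more than $L$ if $i$ gets $a$ or gets nothing. Otherwise $i$ pays $y$, and the others together pay more than $\alpha$.

Machine $i$ gets no task of $T$. A bundle that meets $T$ has charge at least $\min(H,y+r_i(a))\ge V$, while $M\setminus T$ has charge $r_i(T)<V$. By induction, $r_j(M-a)=W_{-j}(M-a)\le y$. So the charge of $j$ is at most $V$, and $j$ does not get all of $T$, which costs it more than $L$.

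Hence some $k\ne i,j$ gets a bundle $S$ that meets $T$. By induction and ($\dagger$),
\[
r_k(M)\ge c_k(S\cap T)+r_k(T\setminus S)=c_k(S\cap T)+W_{-k}(T\setminus S)>V .
\]
Flatten $k$ at some $z\in(V,r_k(M))$. Now $j$ gets nothing, so induction gives
\[
r_j(T)\le r_j(M)\le\alpha+r_j(M-a)\le V.
\]
On the other hand, $W_{-j}(T)>V$ by ($\dagger$) and $z>V$. Thus $j$, the new $c_{-j}$, and a number $L'$ slightly above $V$ form another counterexample. Machines $i$ and $k$ have cost above $L'$ for $a$, and $j$ is no longer counted. This contradicts minimality.

\emph{Upper bound.} Let $C$ be the set of costly tasks of $X$. Suppose that $V=W_{-k}(C)<z<r_k(X)$, and give $k$ the type $z\chi_X$. Its bundle meets $X$ and has charge at most $z$. So $r_k(M\setminus A_k)=0$, and $k$ gets all of $C$.

Take an optimal allocation of $C$ to the other machines, and a machine $i$ with a nonempty part $S_i$ in it. Let $S$ consist of $S_i$ and all tasks of cost zero for $i$. The tasks of $M\setminus S$ that are costly for $c_{-i}$ lie in $C\setminus S_i$. By induction, the charge of $S$ is at most $c_i(S_i)+W_{-i}(C\setminus S_i)\le V$.

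The actual bundle of $i$ avoids $C$. By the lower bound, its charge is at least $r_i(C)\ge W_{-i}(C)$. But $W_{-i}(C)>V$. Indeed, an allocation that uses $k$ costs at least $z$. One that uses neither $i$ nor $k$ costs at least $V$, and genericity excludes equality because $c_i(S_i)>0$. This contradicts (M2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On finite positive instances, the system of Lemma~\ref{lem:ext} is the given mechanism. Rescale as above and take a positive generic instance. By Lemma~\ref{lem:all}, each $A_k$ minimizes $c_k(S)+W_{-k}(M\setminus S)$. So $A_k$ is the bundle of $k$ in some partition of minimum total cost. By genericity, $k$ has the same cost in all such partitions. Summing over $k$ gives $\sum_kc_k(A_k)=W$. Undoing the rescaling proves the theorem.
\end{proof}

Lemma~\ref{lem:all} also determines the payments. They are those of weighted VCG, up to a term that depends only on the reports of the other machines.

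\subsection{Lower bounds on the approximation ratio}\label{sec:lb}

We return to the original units. VCG has ratio at most $n$ on every domain $\mathcal D$, since its makespan is at most $W$.

\begin{corollary}
For $m\ge n$, a mechanism as in Theorem~\ref{thm:main} has ratio at least $\sum_k\lambda_k/\min_k\lambda_k\ge n$. If its ratio is $n$, it minimizes the total cost on every positive generic instance.
\end{corollary}
\begin{proof}
We use the familiar star instance, with additive costs. Let $i$ have the least weight. For $k\in\{1,\dots,n\}$, task $k$ costs 1 on machine $k$. For $k\ne i$, it costs $(1-\eta)\lambda_k/\lambda_i$ on machine $i$. All other costs of these tasks are very large. Any further tasks cost $\eta$ everywhere. Perturb the costs slightly to make the instance $\lambda$-generic.

By Theorem~\ref{thm:main}, machine $i$ gets the tasks $1,\dots,n$. As $\eta\to0$, its load tends to $\sum_k\lambda_k/\lambda_i$, while the optimal makespan tends to 1. The bound equals $n$ only if all weights are equal.
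\end{proof}

For the last result, a coverage function is given as a list of sets $T$ with rational coefficients $z_T$.

\begin{corollary}
Unless $\mathrm{NP}\subseteq\mathrm{P/poly}$, no family of deterministic truthful mechanisms for coverage costs runs in polynomial time and approximates the makespan, or the total cost, within $2^{\mathrm{poly}(n,m)}$.
\end{corollary}
\begin{proof}
Fix $m\ge n$ and take the weights of Theorem~\ref{thm:main}, with $\lambda_1=1$. By Lemma~\ref{lem:weights}, they lie in $[1/\rho,\rho]$, where $\rho=2^{\mathrm{poly}(n,m)}$. Choose rationals $z_k,H_k$ with
\[
\lambda_kz_k\in(1,1+1/n),\qquad\lambda_kH_k\in(2n,3n),
\]
so that no nontrivial combination of these $2n$ products with coefficients in $\{-1,0,1\}$ vanishes. Choosing the numbers one at a time excludes at most $3^{2n}$ values at each step. So polynomially many bits suffice, and we use these numbers as advice.

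Take a set cover instance $E_1,\dots,E_n\subseteq M$, with elements duplicated so that $m\ge n$. Let $c_k=z_k\chi_M+H_k\chi_{M\setminus E_k}$. This instance is positive and $\lambda$-generic. A partition with $A_k\subseteq E_k$ for all $k$ and with $s$ nonempty bundles has weighted cost in $(s,s+1)$. Every other partition has weighted cost above $2n$. By Theorem~\ref{thm:main}, the machines that get nonempty bundles form a minimum set cover.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACKKS26} G.~Anastasiadis, G.~Christodoulou, E.~Koutsoupias, A.~Kov\'acs, and C.~Schecker. Tight bounds for fractional and randomized truthful scheduling. arXiv:2611.06642, 2026.

\bibitem{CE11} C.~Chekuri and A.~Ene. Submodular cost allocation problem and applications. In \emph{ICALP}, 2011.

\bibitem{CKK20} G.~Christodoulou, E.~Koutsoupias, and A.~Kov\'acs. On the Nisan-Ronen conjecture for submodular valuations. In \emph{STOC}, 2020. arXiv:1907.12733.

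\bibitem{CKK21} G.~Christodoulou, E.~Koutsoupias, and A.~Kov\'acs. On the Nisan-Ronen conjecture. In \emph{FOCS}, 2021. arXiv:2011.14434.

\bibitem{CKK23} G.~Christodoulou, E.~Koutsoupias, and A.~Kov\'acs. A proof of the Nisan-Ronen conjecture. In \emph{STOC}, 2023. arXiv:2301.11905.

\bibitem{CKV08} G.~Christodoulou, E.~Koutsoupias, and A.~Vidali. A characterization of 2-player mechanisms for scheduling. In \emph{ESA}, 2008. arXiv:0807.3427.

\bibitem{DN11} S.~Dobzinski and N.~Nisan. Multi-unit auctions: beyond Roberts. In \emph{EC}, 2011. arXiv:1004.1449.

\bibitem{DS08} S.~Dobzinski and M.~Sundararajan. On characterizations of truthful mechanisms for combinatorial auctions and scheduling. In \emph{EC}, 2008.

\bibitem{KV15} A.~Kov\'acs and A.~Vidali. A characterization of $n$-player strongly monotone scheduling mechanisms. In \emph{IJCAI}, 2015.

\bibitem{LMN03} R.~Lavi, A.~Mu'alem, and N.~Nisan. Towards a characterization of truthful combinatorial auctions. In \emph{FOCS}, 2003.

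\bibitem{Li26} Y.~Li. Sharp bounds for truthful-in-expectation scheduling. arXiv:2611.05134, 2026.

\bibitem{NS15} S.~Nath and A.~Sen. Affine maximizers in domains with selfish valuations. \emph{ACM Transactions on Economics and Computation}, 3(4), 2015.

\bibitem{NR01} N.~Nisan and A.~Ronen. Algorithmic mechanism design. \emph{Games and Economic Behavior}, 35:166--196, 2001.

\bibitem{NR07} N.~Nisan and A.~Ronen. Computationally feasible VCG mechanisms. \emph{Journal of Artificial Intelligence Research}, 29:19--47, 2007.

\bibitem{PSS08} C.~Papadimitriou, M.~Schapira, and Y.~Singer. On the hardness of being truthful. In \emph{FOCS}, 2008.

\bibitem{Rob79} K.~Roberts. The characterization of implementable choice rules. In \emph{Aggregation and Revelation of Preferences}, pages 321--348. North-Holland, 1979.

\bibitem{WXZ26} W.~Wang, C.~Xu, and Y.~Zhang. Tight analysis of randomized truthful scheduling: an $(m+1)/2$ lower bound. arXiv:2611.05142, 2026.

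\end{thebibliography}

\end{document}
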